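# On the generation of dispersive shock waves from a vacuum point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the semiclassical defocusing nonlinear Schrödinger equation with odd initial data such as $\tanh x$. The dispersionless system breaks down at the zero of the amplitude, where it is not strictly hyperbolic and Dubrovin's universality conjecture does not apply. We prove that near this point the solution is a rescaled copy of one universal wave, of amplitude proportional to $\epsilon^{1/4}$, up to an error $\mathcal O(\epsilon^{7/12})$. The slope of this wave at the vacuum point is a Painlevé-IV transcendent. The data need not be analytic, and the scattering data are not modified.

*Keywords:* Semiclassical limit, dispersive shock wave, vacuum point, Painlevé-IV equation, universality.

## 1. Introduction

A dispersive shock wave (DSW) is the train of oscillations that takes the place of a shock in a weakly dispersive medium. A standard model is the defocusing nonlinear Schrödinger (NLS) equation
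$$
i\epsilon\psi_t+\tfrac12\epsilon^2\psi_{xx}-|\psi|^2\psi=0,\qquad \psi(x,0)=A(x)e^{iS(x)/\epsilon}, \tag{1}
$$
in the semiclassical limit $\epsilon\to0$. If the solution is written in amplitude-phase form and dispersion is neglected, the Riemann invariants $\alpha=-\frac12S_x-A$ and $\beta=-\frac12S_x+A$ satisfy
$$
\alpha_t=\tfrac12(3\alpha+\beta)\alpha_x,\qquad \beta_t=\tfrac12(3\beta+\alpha)\beta_x. \tag{2}
$$
A DSW is born where a solution of (2) develops an infinite slope.

The weak limit of (1) was obtained by Jin, Levermore, and McLaughlin [16], using the method of Lax and Levermore [18]. Miller [19] derived strong asymptotics by the steepest descent method of [8]. His analysis concerns the solution generated by an approximation of the reflection coefficient. It applies where the number of phases is constant, and its error is $\mathcal O((\log\epsilon^{-1})^{-1/2})$. It does not reach the point at which the DSW is generated.

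Near a generic point of this kind only one Riemann invariant breaks, and the solution is expected to be described by the second equation of the Painlevé-I hierarchy [9, 10]. Claeys and Grava [5] proved this for the Korteweg-de Vries equation with analytic data. Other universal profiles have been established for the focusing NLS equation [1, 3] and the sine-Gordon equation [4], in each case after modifying the data. For the Benjamin-Ono equation see [12].

The DSW generated by the dark beam $\psi(x,0)=\tanh x$, observed by Conti et al. [7], falls outside this theory. Moro and Trillo [20] solved (2) for the density $\tanh^2x$ and showed that both Riemann invariants break at the vacuum point $x=0$ at time $\pi/4$. They noted that the Painlevé-I description does not apply there, and they studied dispersive effects numerically. To our knowledge the dispersive profile has not been identified before, even formally.

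This paper identifies that profile and proves that it is universal for the exact solutions of (1). The results are stated in §2, and the profile is constructed in §3. The direct and inverse problems are treated in §4 and §5.

## 2. Universality at a vacuum point

### 2.1. The initial data

Let $A$ and $u_0=S'$ be real, odd, smooth, and bounded with all derivatives, and let $S(0)=0$. Unless a time is indicated, $\alpha=-\frac12u_0-A$ and $\beta=-\frac12u_0+A$ refer to $t=0$. We assume
$$
A'(0)>0,\qquad \beta'(0)>0 .
$$
Odd solutions of (1) are also solutions on $x>0$ with a reflecting wall, $\psi(0,t)=0$.

For $\lambda>0$ set $p=\lambda+\frac12u_0$ and $\kappa=\sqrt{p^2-A^2}=\sqrt{(\lambda-\alpha)(\lambda-\beta)}$. Let $x(\lambda)\in(0,\infty]$ be the first positive zero of $\kappa$, and define
$$
\tau(\lambda):=\frac1{2\lambda}\int_0^{x(\lambda)}\frac p\kappa\,dx\in(0,\infty].
$$
For small $\lambda$, $x(\lambda)$ is a simple root of $\beta(x)=\lambda$, and we put $\theta(\lambda):=\int_0^{x(\lambda)}\kappa\,dx$. Since $\alpha$ and $\beta$ are odd, the substitution $x=\lambda y$ shows that $\theta/\lambda^2$ is a smooth function of $\lambda^2$. We define $t_c>0$ and $c$ by
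$$
\theta(\lambda)=t_c\lambda^2+c\lambda^4+\mathcal O(\lambda^6),\qquad\text{so that}\qquad \tau(\lambda)=\frac{\theta'(\lambda)}{2\lambda}=t_c+2c\lambda^2+\mathcal O(\lambda^4). \tag{3}
$$

The constant $t_c$ is the breaking time at the vacuum point. Indeed, under (2) the slopes $a=\alpha_x(0,t)$ and $b=\beta_x(0,t)$ obey $\dot a=\frac12a(3a+b)$ and $\dot b=\frac12b(3b+a)$. The integral $\int_0^{1/b}\sqrt{(1-ay)(1-by)}\,dy$ equals $t_c$ initially and decreases at unit rate.

One may think of $\tau(\lambda)$ as the time at which the wave reflected from the turning point $x(\lambda)$ reaches the origin. Our hypothesis says that the waves starting nearest the origin arrive first:
$$
c>0\qquad\text{and}\qquad\tau(\lambda)>t_c\ \text{ for all }\lambda>0. \tag{H}
$$

For example, if $u_0=0$ then
$$
t_c=\frac{\pi}{4A'(0)},\qquad c=-\frac{\pi A'''(0)}{32A'(0)^4}.
$$
In this case (H) holds whenever $|A'|\le A'(0)$ and $A'''(0)\neq0$, because $\int_0^{x(\lambda)}|A'|\kappa^{-1}dx\ge\pi/2$ when $x(\lambda)$ is finite. This covers $\tanh x$ (with $t_c=\pi/4$ and $c=\pi/16$), $xe^{-x^2}$, and $\sin x$.

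### 2.2. The profile and the main result

Let $\sigma_1,\sigma_3$ be the Pauli matrices. For real $X,T$ put
$$
\vartheta(z):=z^4-Tz^2-Xz,\qquad
\mathbf U:=\begin{bmatrix}1&-e^{2i\vartheta}\\0&1\end{bmatrix},\qquad
\mathbf L:=\begin{bmatrix}1&0\\e^{-2i\vartheta}&1\end{bmatrix}.
$$
Consider the following Riemann-Hilbert (RH) problem for a $2\times2$ matrix $\mathbf M(z;X,T)$.

- **Analyticity:** $\mathbf M$ is analytic off the four rays $\arg z=\pm\pi/8,\pm7\pi/8$, oriented outward. It has continuous boundary values for $z\ne0$, and $\mathbf M=\mathcal O(|z|^{-1/3})$ as $z\to0$.
- **Jump Condition:** $\mathbf M_+=\mathbf M_-\mathbf U$ for $\arg z=\pi/8,-7\pi/8$, and $\mathbf M_+=\mathbf M_-\mathbf L$ for $\arg z=-\pi/8,7\pi/8$.
- **Normalization:** $\mathbf M=\mathbb I+\mathbf M_1z^{-1}+\mathcal O(z^{-2})$ as $z\to\infty$.

Define $\Psi(X,T):=2i(\mathbf M_1)_{12}$.

**Theorem 2.1.** *The RH problem has a unique solution for all real $X,T$. The function $\Psi$ is smooth and odd in $X$. It satisfies $i\Psi_T+\frac12\Psi_{XX}-|\Psi|^2\Psi=0$ and the ordinary differential equation*
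$$
\mathcal K[\Psi]+2T(\Psi_{XX}-2|\Psi|^2\Psi)-2i(X\Psi)_X=0, \tag{4}
$$
*where*
$$
\mathcal K[\Psi]:=\Psi_{XXXX}-8|\Psi|^2\Psi_{XX}-2\Psi^2\bar\Psi_{XX}-6\bar\Psi\Psi_X^2-4|\Psi_X|^2\Psi+6|\Psi|^4\Psi .
$$
*The function $q(T):=\frac i2\Psi_X(0,T)$ satisfies*
$$
q''-2|q|^2q+i(Tq)'=0,\qquad |q'+iTq|^2=|q|^4+\tfrac1{36}. \tag{5}
$$

In particular $\Psi\not\equiv0$. The first equation in (5) is the similarity reduction of NLS related to Painlevé-IV in [2]. Explicitly, (5) implies that $\sigma:=-T|q|^2-2\,\mathrm{Im}(\bar qq')$ satisfies $\sigma'=|q|^2$ and
$$
(\sigma'')^2+(T\sigma'-\sigma)^2=4\sigma'\left((\sigma')^2+\tfrac1{36}\right).
$$
After a complex rescaling this is the $\sigma$-form of Painlevé-IV [15].

**Theorem 2.2.** *Let the data be as in §2.1 and satisfy* (H). *For each small $\epsilon$, let $\psi$ be a smooth odd solution of* (1) *on $\mathbb R\times[0,t_1]$, where $t_1>t_c$ is fixed, with $\psi$ and $\psi_x$ bounded. (The bounds may depend on $\epsilon$.) Put*
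$$
X=\frac{x}{c^{1/4}\epsilon^{3/4}},\qquad T=\frac{t-t_c}{(c\epsilon)^{1/2}}.
$$
*Then, uniformly for $(X,T)$ in compact subsets of $\mathbb R^2$,*
$$
\psi(x,t)=\Big(\frac\epsilon c\Big)^{1/4}\Psi(X,T)+\mathcal O(\epsilon^{7/12}),\qquad\epsilon\to0. \tag{6}
$$

Such solutions exist for Schwartz data, periodic data, and finite-density data like $\tanh x$ (see [23]), and they are odd by uniqueness. The data enter the leading term of (6) only through $t_c$ and $c$. The exponents $\frac14,\frac34,\frac12$ for amplitude, space, and time replace the exponents $\frac27,\frac67,\frac47$ of the generic catastrophe.

**Remark 2.1.** Isomonodromic NLS solutions with a quartic phase appear in the theory of weakly nonlinear cusp caustics [14, 17], where $z=0$ is a regular point. Here the singularity $z^{\pm1/3}$ records the vacuum point.

The proof of Theorem 2.2 uses two known ideas. First, the Weyl function of the data determines the boundary values of $\psi$ through the time half of the Lax pair [11, 22]. Second, inverse scattering for non-decaying potentials can be carried out with Hankel operators [13]. The new points are a description of the Hankel symbol that is uniform down to $\lambda=0$, and a bound on the Hankel operator that is uniform at the breaking time.

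## 3. Construction of the profile

In this section we prove Theorem 2.1.

*Behavior at the origin.* The matrix $\boldsymbol\Phi:=\mathbf Me^{i\vartheta\sigma_3}$ has the constant jumps
$$
\mathbf U_0=\begin{bmatrix}1&-1\\0&1\end{bmatrix},\qquad \mathbf L_0=\begin{bmatrix}1&0\\1&1\end{bmatrix}.
$$
Their product around the origin is $(\mathbf U_0\mathbf L_0)^2$. Its eigenvalues are $e^{\pm2\pi i/3}$, since $\mathbf U_0\mathbf L_0$ has trace $1$. So there is a matrix $\mathbf C$ of determinant $1$, constant in each sector, such that $z^{\sigma_3/3}\mathbf C$ has the same jumps. By removability of singularities, the growth condition at $z=0$ is equivalent to
$$
\boldsymbol\Phi=\mathbf G(z)z^{\sigma_3/3}\mathbf C,\qquad\mathbf G\text{ analytic near }0. \tag{7}
$$
Liouville's theorem gives $\det\mathbf M=1$ and uniqueness. Uniqueness in turn gives
$$
\mathbf M(z)=\sigma_1\overline{\mathbf M(\bar z)}\sigma_1,\qquad \mathbf M(-z;-X,T)=\mathbf M(z;X,T).
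$$
Hence $\Psi$ is odd in $X$.

*Closing the lenses.* Define $\mathbf N:=\mathbf M\mathbf U$ where $0<\arg(\pm z)<\pi/8$, $\mathbf N:=\mathbf M\mathbf L^{-1}$ where $-\pi/8<\arg(\pm z)<0$, and $\mathbf N:=\mathbf M$ elsewhere. The triangular factors are bounded where they are used. The matrix $\mathbf N$ is analytic off $\mathbb R$, and its boundary values from above and below satisfy $\mathbf N_+=\mathbf N_-\mathbf V$, where
$$
\mathbf V=\mathbf L\mathbf U=\begin{bmatrix}1&-e^{2i\vartheta}\\e^{-2i\vartheta}&0\end{bmatrix}\quad(z>0),\qquad \mathbf V=(\mathbf L\mathbf U)^{-1}\quad(z<0).
$$

*Existence.* In the unit disk replace $\mathbf M$ by the matrix $\mathbf G$ of (7). This gives an equivalent RH problem whose jumps are analytic, have determinant $1$, decay rapidly to $\mathbb I$, and are consistent at the intersection points. The associated singular integral operator is Fredholm of index zero [24]. It therefore suffices to show that a solution of the problem with $\mathbf M=\mathcal O(z^{-1})$ at infinity vanishes.

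For such a solution, $\mathbf N(z)\mathbf N(\bar z)^\dagger$ is analytic in $\mathbb C_+$. It is $\mathcal O(z^{-2})$ at infinity and $\mathcal O(|z|^{-2/3})$ at zero. Cauchy's theorem gives
$$
\int_{\mathbb R}\mathbf N_-(\mathbf V+\mathbf V^\dagger)\mathbf N_-^\dagger\,dz=0.
$$
Now $\mathbf V+\mathbf V^\dagger$ equals $\mathrm{diag}(2,0)$ for $z>0$ and $\mathrm{diag}(0,2)$ for $z<0$. So each column of $\mathbf N_-$ vanishes on a half-line. Thus $\mathbf N=0$ in $\mathbb C_-$, and by the jump condition also in $\mathbb C_+$.

The solution therefore exists and depends smoothly on $(X,T)$. It has a full expansion at infinity, and its bounds are locally uniform in $(X,T)$.

*Differential equations.* By (7), $\boldsymbol\Phi_X\boldsymbol\Phi^{-1}$ and $\boldsymbol\Phi_T\boldsymbol\Phi^{-1}$ are entire. Expanding at infinity shows that $\boldsymbol\Phi$ satisfies the Lax pair (8) below with $(\epsilon,\lambda,x,t,\psi)$ replaced by $(1,z,X,T,\Psi)$. Hence $\Psi$ solves the NLS equation.

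Write $\mathbf M\sigma_3\mathbf M^{-1}\sim\sum_{n\ge0}\mathcal L_nz^{-n}$, where $\mathcal L_n$ has rows $(a_n,b_n)$ and $(-\bar b_n,-a_n)$. The $X$-equation gives $b_{n+1}=\frac i2b_{n,X}+ia_n\Psi$, and the $a_n$ follow from $(\mathbf M\sigma_3\mathbf M^{-1})^2=\mathbb I$. Starting from $a_0=1$, $b_0=0$, we find $a_1=0$, $a_2=\frac12|\Psi|^2$, and
$$
b_1=i\Psi,\qquad b_2=-\tfrac12\Psi_X,\qquad b_3=-\tfrac i4(\Psi_{XX}-2|\Psi|^2\Psi),\qquad b_5=\tfrac i{16}\mathcal K[\Psi].
$$
By (7), the matrix
$$
\boldsymbol\Phi_z\boldsymbol\Phi^{-1}=\mathbf M_z\mathbf M^{-1}+i\vartheta'\mathbf M\sigma_3\mathbf M^{-1}
$$
is a polynomial plus a simple pole at $0$, whose residue has eigenvalues $\pm\frac13$. Its $z^{-2}$ coefficient vanishes, so $\mathbf M_1=i(4\mathcal L_5-2T\mathcal L_3-X\mathcal L_2)$. The $(1,2)$ entry of this identity is (4).

At $X=0$, $\mathbf M$ is a function of $\zeta=z^2$ and $\vartheta=\zeta^2-T\zeta$. The $T$-equation then has the form of the $X$-equation, with $(z,\Psi)$ replaced by $(\zeta,q)$. Repeat the calculation in $\zeta$. The $\zeta^{-2}$ coefficient gives $2b_3-Tb_2+\frac12q=0$, which is the first equation in (5). The residue is now $i(2\mathcal L_2-T\mathcal L_1)$, with eigenvalues $\pm\frac16$. Squaring it gives the second equation. ∎

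## 4. Analysis of the direct problem

From now on $C$ denotes positive constants independent of $\epsilon$. We write $H^p_\pm$ for the Hardy spaces of $\mathbb C_\pm$, and $P_-$ for the orthogonal projection onto $H^2_-$.

### 4.1. Weyl functions

The Lax pair for (1) is
$$
\epsilon\mathbf w_x=\begin{bmatrix}-i\lambda&\psi\\\bar\psi&i\lambda\end{bmatrix}\mathbf w,\qquad
\epsilon\mathbf w_t=\begin{bmatrix}-i\lambda^2-\frac i2|\psi|^2&\lambda\psi+\frac i2\epsilon\psi_x\\ \lambda\bar\psi-\frac i2\epsilon\bar\psi_x&i\lambda^2+\frac i2|\psi|^2\end{bmatrix}\mathbf w. \tag{8}
$$
For $\mathrm{Im}\,\lambda>0$ the $x$-equation has a solution that is square integrable at $+\infty$, unique up to a scalar. The ratio $f(\lambda;x,t):=w_1/w_2$ of this *Weyl solution* is analytic in $\lambda$ [6]. Integrating the derivative of $|w_2|^2-|w_1|^2$ gives
$$
|w_2(x)|^2-|w_1(x)|^2=\frac{2\,\mathrm{Im}\,\lambda}{\epsilon}\int_x^\infty|\mathbf w|^2dx', \tag{9}
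$$
so $|f|<1$. The Riccati equation $\epsilon f_x=-2i\lambda f+\psi-\bar\psi f^2$ implies $\epsilon|f|_x\ge2(\mathrm{Im}\,\lambda)|f|-|\psi|$. Hence
$$
|f(\lambda;x,t)|\le\frac1\epsilon\int_0^\infty e^{-2s\,\mathrm{Im}\lambda/\epsilon}|\psi(x+s,t)|\,ds. \tag{10}
$$
In particular, $f_0(\lambda):=f(\lambda;0,0)$ satisfies
$$
|f_0(\lambda)|\le \frac{\epsilon\|A'\|_\infty}{4(\mathrm{Im}\,\lambda)^2}. \tag{11}
$$

The coefficients of the $t$-equation are bounded in $x$, so its flow maps Weyl solutions to Weyl solutions. At $x=0$ we have $\psi=0$, and with $\nu:=\lambda^2/\epsilon$ the $t$-equation becomes
$$
\mathbf w_t=\begin{bmatrix}-i\nu&q_\epsilon\\\bar q_\epsilon&i\nu\end{bmatrix}\mathbf w,\qquad q_\epsilon(t):=\tfrac i2\psi_x(0,t). \tag{12}
$$
This is again a Dirac system. Its spectral datum is
$$
F(\nu):=f_0(\sqrt{\epsilon\nu}),\qquad\nu\in\mathbb C_+,
$$
where the root lies in the first quadrant. We have $F\in H^\infty_+$ and $|F|\le1$, and we also write $F$ for the boundary values on $\mathbb R$.

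### 4.2. The spectral datum up to the breaking time

Set $\ell:=\epsilon^{0.49}$. Call an $\epsilon$-dependent bounded function on $\mathbb R$ *negligible* if it can be written as
$$
E(\nu)+e^{i(2t_c+\ell)\nu}H(\nu),\qquad H\in H^\infty_+,\qquad \|E\|_\infty+\big\||\nu|^{1/3}E\big\|_{2}\le C. \tag{13}
$$

**Proposition 4.1.** *Let $F^{\rm mod}(\nu):=-\mathbf 1_{\nu>0}\,e^{2i(t_c\nu+c\epsilon\nu^2)}$. Then $F-F^{\rm mod}$ is negligible.*

The proof uses one lemma for small $\lambda$ and one for the remaining $\lambda$. Fix a small $\lambda_0>0$, and put $\nu_0:=\lambda_0^2/\epsilon$. For $\nu\le2\nu_0$ define $F^{\rm wkb}(\nu):=-\mathbf 1_{\nu>0}\,e^{2i\theta(\sqrt{\epsilon\nu})/\epsilon}$.

**Lemma 4.2.** $\displaystyle\int_{-\infty}^{2\nu_0}|\nu|^{2/3}|F-F^{\rm wkb}|^2d\nu\le C$.

*Proof.* For $\nu<0$, (11) gives $|F|\le C/|\nu|$. Bounded $\nu$ are harmless since $|F|\le1$. So let $\nu\le2\nu_0$ be large and positive, and let $\lambda=\sqrt{\epsilon\nu}$.

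In the $x$-equation at $t=0$, substitute $x=\lambda y$ and
$$
\mathbf w=e^{i(S/(2\epsilon)-\pi/4)\sigma_3}\begin{bmatrix}P+iQ\\P-iQ\end{bmatrix}.
$$
The result is
$$
P_y=\nu aQ,\qquad Q_y=-\nu bP,\qquad a:=1-\frac{\alpha(\lambda y)}\lambda,\qquad b:=1-\frac{\beta(\lambda y)}\lambda .
$$
Since $\alpha'(0)<\beta'(0)$, we can fix $y_2>y_1>1/\beta'(0)$ with $\alpha'(0)y_2<1$. If $\lambda_0$ is small, then on $[0,y_2]$ the function $a$ is positive and $b$ has a single simple zero, which lies to the left of $y_1$. All of this is uniform in $\lambda$, and $a,b$ are smooth in $(y,\lambda)$ up to $\lambda=0$.

The function $Y=a^{-1/2}P$ solves $Y''=[-\nu^2ab+a^{1/2}(a^{-1/2})'']Y$. For such an equation, Olver's theorem [21, Ch. 11, Thm. 3.1] provides a solution approximated, together with its derivative, by the Airy function $\mathrm{Ai}$. The error is $\mathcal O(1/\nu)$ relative to the Airy envelope, uniformly in $\lambda$. After normalization we obtain a real solution with
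$$
(P+iQ)(0)=e^{i(\theta/\epsilon-\pi/4)}+\mathcal O(1/\nu).
$$
The corresponding vector $\hat{\mathbf w}$ is $\mathcal O(\nu^{1/6})$ on $[0,y_2]$ and $\mathcal O(e^{-\nu/C})$ on $[y_1,y_2]$. The number $\hat F:=\hat w_1(0)/\hat w_2(0)$ satisfies
$$
|\hat F|=1,\qquad \hat F=F^{\rm wkb}(\nu)+\mathcal O(1/\nu).
$$

We compare $\hat{\mathbf w}$ with the Weyl solution $\mathbf w$ at $\lambda'=\sqrt{\epsilon(\nu+i\nu^{-6})}$, normalized by $w_2(0)=1$. By (9), $\|\mathbf w\|_{L^2(dy)}\le C\nu^3$. The determinant $D:=\det[\mathbf w,\hat{\mathbf w}]$ satisfies
$$
|D_y|\le C\frac{\lambda|\lambda'-\lambda|}{\epsilon}|\mathbf w||\hat{\mathbf w}|\le C\nu^{-6}|\mathbf w||\hat{\mathbf w}|.
$$
At some point of $[y_1,y_2]$ we have $|D|\le C\nu^3e^{-\nu/C}$. Integrating back to $y=0$ gives $|F(\nu+i\nu^{-6})-\hat F|\le C\nu^{-2}$.

On $\mathbb R$ we have $|F-\hat F|^2\le2-2\,\mathrm{Re}(\overline{\hat F}F)$. Integrate this against the Poisson kernel of the point $\nu+i\nu^{-6}$. It follows that the mean of $|F-\hat F|^2$ over $[\nu,\nu+\nu^{-6}]$ is $\mathcal O(\nu^{-2})$. On this interval $F^{\rm wkb}$ varies by $\mathcal O(\nu^{-6})$, so the mean of $|F-F^{\rm wkb}|^2$ is also $\mathcal O(\nu^{-2})$. Summing over such intervals proves the lemma. ∎

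**Lemma 4.3.** *There are $\delta,\lambda_1>0$ with the following property. For each $N\ge2$ there is a polynomial $F_N$ in $\epsilon$ and $1/\lambda$, with $F_N=\mathcal O(\epsilon/|\lambda|^2)$ for $|\lambda|\ge\lambda_0$. For each $K>0$, on the half-line $\mathrm{Re}\,\nu\ge\nu_0$, $\mathrm{Im}\,\nu=\eta:=K\log\epsilon^{-1}$, it satisfies*
$$
|F-F_N|\le Ce^{-2(t_c+2\delta)\eta}\,\mathbf 1_{\mathrm{Re}\lambda\le\lambda_1}+C\epsilon^{N-1}|\lambda|^{1-N}.
$$

*Proof.* Here $\mathrm{Re}\,\lambda\ge\lambda_0$ and $\mathrm{Im}\,\lambda=\epsilon\eta/(2\,\mathrm{Re}\,\lambda)$. The function $r:=e^{-iS/\epsilon}f(\lambda;x,0)$ satisfies
$$
\epsilon r_x=A-2ipr-Ar^2,\qquad|r|<1.
$$
Away from turning points this equation has the formal solution $\sum\epsilon^nr_n$, where
$$
r_0=\frac{-iA}{p+\kappa},\qquad r_n=\frac i{2\kappa}\Big(r_{n-1,x}+A\sum_{j=1}^{n-1}r_jr_{n-j}\Big).
$$
Each $r_n$ is $\mathcal O(|\lambda|^{-n-1})$ with its $x$-derivatives. Let $R:=\sum_{n<N}\epsilon^nr_n$ and $\tilde R(\lambda):=\overline{R(\bar\lambda)}$, and let $F_N$ be the value of $R$ at $x=0$. There $A=0$ and $p=\kappa=\lambda$, so $F_N$ has the stated form.

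Work on an interval $[0,x_1]$ on which $\mathrm{Re}\,p-|A|$ is bounded below by a positive constant. There $|R|,|\tilde R|\le1-1/C$, so $\varrho:=(r-R)/(1-\tilde Rr)$ is bounded. Direct differentiation gives
$$
\epsilon\varrho_x=\big(-2ip+A(\tilde R-R)\big)\varrho+\mathcal O(\epsilon^N|\lambda|^{-N}), \tag{14}
$$
and the coefficient of $\varrho$ equals $-2i\kappa+\mathcal O(\epsilon|\lambda|^{-2})$. Also $|F-F_N|\le2|\varrho(0)|$.

Choose $\lambda_1$ much larger than $1+\|A\|_\infty+\|u_0\|_\infty$. If $\mathrm{Re}\,\lambda>\lambda_1$, take $x_1=\infty$. The real part of the coefficient in (14) is then at least $\mathrm{Im}\,\lambda$. Integrating from $+\infty$ gives $|\varrho(0)|\le C\epsilon^{N-1}|\lambda|^{1-N}$.

For $\mathrm{Re}\,\lambda\in[\lambda_0,\lambda_1]$ we use (H) and compactness. They provide $\delta>0$ and finitely many admissible $x_1<\infty$ such that, for each $\mathrm{Re}\,\lambda$, one of them satisfies
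$$
\frac1{2\lambda}\int_0^{x_1}\frac p\kappa\,dx\ \ge\ t_c+2\delta
$$
with $\lambda$ replaced by its real part. Since $\partial_\lambda\kappa=p/\kappa$, it follows that
$$
\frac2\epsilon\int_0^{x_1}\mathrm{Im}\,\kappa\,dx\ge2(t_c+2\delta)\eta-o(1).
$$
Integrating (14) from $x_1$ to $0$ finishes the proof. ∎

*Proof of Proposition 4.1.* Write $\check G(s):=\frac1{2\pi}\int G(\nu)e^{-i\nu s}d\nu$, in the sense of distributions. A bounded function $G$ is negligible if
$$
|\check G(s)|+|\check G'(s)|\le \frac C{1+s^2}\qquad\text{for }s\le2t_c+2\ell. \tag{15}
$$
To see this, let $\check E$ be the product of $\check G$ and a smooth monotone cutoff that equals $1$ for $s\le2t_c+\ell$ and $0$ for $s\ge2t_c+2\ell$. Then $|E|\le C/(1+|\nu|)$. The function $G-E$ is bounded with spectrum in $[2t_c+\ell,\infty)$, so it belongs to $e^{i(2t_c+\ell)\nu}H^\infty_+$.

Let $\nu_1:=\epsilon^{-0.52}$. For $j=0,1$ put $\chi_j(\nu):=\chi(\nu/\nu_j)$, where $\chi$ is smooth, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. Then
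$$
\begin{aligned}
F-F^{\rm mod}={}&\chi_0(F-F^{\rm wkb})+\chi_1(F^{\rm wkb}-F^{\rm mod})+(1-\chi_0)F_N\\
&+(\chi_0-\chi_1)F^{\rm wkb}-(1-\chi_1)F^{\rm mod}+(1-\chi_0)(F-F_N).
\end{aligned}
$$

*The first three terms* satisfy the bounds on $E$ in (13). For the first this is Lemma 4.2, and the third is $\mathcal O(1/\nu)$. By (3) the second is $\mathcal O(\epsilon^2\nu^3)$, and
$$
\int_0^{2\nu_1}\epsilon^4\nu^{20/3}d\nu\le C\epsilon^4\nu_1^{23/3}\le C.
$$

*The fourth and fifth terms* are supported in $\nu\ge\nu_1$. For small $\lambda_0$, (3) shows that their phases $\Theta$ satisfy $\Theta'\ge2t_c+2c\epsilon\nu$ and $|\Theta^{(j)}|\le C_j\epsilon\nu^{2-j}$ for $j\ge2$. Since $\ell=o(\epsilon\nu_1)$, for $s\le2t_c+2\ell$ we have
$$
\Theta'-s\ge\frac{\epsilon\nu+|s-2t_c|}{C}.
$$
Each integration by parts in $\check G$ or $\check G'$ therefore gains a factor $C[\nu(\epsilon\nu+|s-2t_c|)]^{-1}$. This factor is at most $C\nu^{-1/13}$, and also at most $C/(1+|s|)$. Hence (15) holds.

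*For the last term*, extend $1-\chi_0$ to the strip $0\le\mathrm{Im}\,\nu\le\eta$ by its Taylor polynomial of degree $n$ in $i\,\mathrm{Im}\,\nu$. The extension is bounded. Its $\bar\partial$-derivative is $\mathcal O(\epsilon^{n+1}(\mathrm{Im}\,\nu)^n)$ and is supported in $\nu_0\le\mathrm{Re}\,\nu\le2\nu_0$.

The function $F-F_N$ is bounded and analytic on the support of the extension. So Stokes' formula, applied after pairing with a test function of $s$, writes $\check G$ as an integral over $\mathrm{Im}\,\nu=\eta$ plus an area integral. The same holds for $\check G'$. For $s\le2t_c+2\delta$, Lemma 4.3 bounds their sum by
$$
Ce^{s\eta}\Big(\epsilon^{-2}e^{-2(t_c+2\delta)\eta}+\epsilon^{N-3}\Big)+C\epsilon^{n-1}\int_0^\eta y^ne^{sy}dy .
$$
Choosing first $K$, and then $N$ and $n$, sufficiently large gives (15). ∎

## 5. Analysis of the inverse problem

Put $h:=(\epsilon/c)^{1/4}$ and $d:=(c\epsilon)^{1/2}$, and introduce
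$$
\lambda=hz,\qquad\zeta=z^2=d\nu,\qquad t=t_c+dT,\qquad\Psi_\epsilon(X,T):=h^{-1}\psi(x,t).
$$
Then $\Psi_\epsilon$ solves the NLS equation with $\epsilon=1$. We must show that $\Psi_\epsilon-\Psi=\mathcal O(\epsilon^{1/3})$. All estimates below are uniform for $T$ in a fixed compact set.

Regard the symbol $\phi_\epsilon:=Fe^{-2i\nu t}$ as a function of $\zeta$. Proposition 4.1 gives
$$
\phi_\epsilon=\phi+E+g,\qquad\phi(\zeta):=-\mathbf 1_{\zeta>0}\,e^{2i(\zeta^2-T\zeta)}, \tag{16}
$$
where a unimodular factor has been absorbed into $E$. The function $g$ is bounded by $C$ on $\mathbb R$, and it lies in $e^{i\Lambda\zeta}H^\infty_+$ with $\Lambda:=\ell/d-2T\ge\epsilon^{-0.01}/C$. Hence
$$
|g(\zeta)|\le Ce^{-\Lambda\,\mathrm{Im}\zeta},\qquad\zeta\in\mathbb C_+.
$$
In the measure $d\zeta$, the bounds (13) and the Cauchy-Schwarz inequality give
$$
\big\||\zeta|^{1/3}E\big\|_2\le Cd^{5/6},\qquad\big\||\zeta|^{-1/6}E\big\|_2\le Cd^{1/3},\qquad\big\||\zeta|^{-1/3}E\big\|_1\le Cd^{2/3}. \tag{17}
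$$

### 5.1. A uniform bound for the Hankel operator

Define $\mathbb H_\epsilon:H^2_+\to H^2_-$ by $\mathbb H_\epsilon u:=P_-(\phi_\epsilon u)$. Since $|\phi_\epsilon|\le1$, its norm is at most $1$.

**Lemma 5.1.** *For small $\epsilon$, $\|\mathbb H_\epsilon\|\le1-1/C$.*

*Proof.* Otherwise there are $\epsilon_n\to0$, $T_n\to T$, and unit vectors $u_n\in H^2_+(d\nu)$ with $\|\mathbb H_{\epsilon_n}u_n\|\to1$. The operator $\mathbb H_\epsilon$ annihilates $e^{2i\nu t}H^2_+$. So we may assume that $\check u_n$ is supported in $[0,2t_1]$, and then the $u_n$ are uniformly bounded and equicontinuous.

By (11) there is a constant $\nu_*$ such that $|\phi_\epsilon|\le\frac12$ for $\nu<-\nu_*$. Since $\|\phi_{\epsilon_n}u_n\|\to1$,
$$
\int_{-\infty}^{-\nu_*}|u_n|^2d\nu\to0. \tag{18}
$$
An $H^2_+$ function that vanishes on a half-line is zero. Hence $u_n\to0$ weakly, and so locally uniformly. With (13) this gives $\|Eu_n\|\to0$.

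The unit vectors $v_n(\zeta):=d^{-1/2}u_n(\zeta/d)$ also tend weakly to zero, because by (18) every weak limit point vanishes for $\zeta<0$. From (16) we conclude that $\|P_-(\phi v_n)\|\to1$.

The map $v\mapsto P_-(\phi v)$ is unitarily equivalent to the integral operator on $L^2(0,\infty)$ with kernel $k(y+y')$. Here
$$
k(y)=-\frac1{2\pi}\int_0^{\infty e^{i\pi/4}}e^{2i(\zeta^2-T\zeta)+i\zeta y}\,d\zeta=-\frac i{2\pi(1+y)}+\mathcal O\big((1+y)^{-2}\big).
$$
By Hilbert's inequality, the first term gives an operator of norm at most $\frac12$. The remainder gives a Hilbert-Schmidt operator that depends continuously on $T$. Hence $\limsup\|P_-(\phi v_n)\|\le\frac12$, a contradiction. ∎

### 5.2. Comparison at the vacuum point

For vector functions write $\mathbf v^\#(\zeta):=\sigma_1\overline{\mathbf v(\bar\zeta)}$.

*The model.* Let $\mathbf m(\zeta):=\mathbf N(z;0,T)$, which is well defined because $\mathbf N$ is even in $z$ at $X=0$. Denote its columns in $\mathbb C_+$ by $[\boldsymbol\mu,\boldsymbol\omega]$. By §3, $\mathbf m=[\boldsymbol\omega^\#,\boldsymbol\mu^\#]$ in $\mathbb C_-$, and
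$$
\det\mathbf m=1,\qquad|\mathbf m|\le C(1+|\zeta|^{-1/6}),\qquad\boldsymbol\mu-\mathbf e_1\in H^2_+ .
$$
The jump condition reads $\boldsymbol\omega=\boldsymbol\mu^\#+\phi\boldsymbol\mu$ on $\mathbb R$.

*The true solution.* Let $\mathbf W(t;\nu)$ be the fundamental solution of (12) with $\mathbf W(0;\nu)=\mathbb I$, and put $\boldsymbol\mu_\epsilon:=\mathbf W\mathbf e_1e^{i\nu t}$. Its components satisfy
$$
\mu_{\epsilon,1}(t)=1+\int_0^tq_\epsilon\mu_{\epsilon,2}\,ds,\qquad\mu_{\epsilon,2}(t)=\int_0^te^{2i\nu(t-s)}\bar q_\epsilon\mu_{\epsilon,1}\,ds. \tag{19}
$$
So, for fixed $\epsilon$, $\boldsymbol\mu_\epsilon$ is entire and equals $\mathbf e_1+\mathcal O(1/\nu)$ in $\overline{\mathbb C}_+$. By symmetry, $\boldsymbol\mu_\epsilon^\#=\mathbf W\mathbf e_2e^{-i\nu t}$.

Since the flow preserves Weyl solutions, for $\mathrm{Im}\,\lambda>0$ we have
$$
\mathbf v:=\boldsymbol\mu_\epsilon^\#+f_0(\lambda)e^{-2i\nu t}\boldsymbol\mu_\epsilon=\begin{bmatrix}f(\lambda;0,t)\\1\end{bmatrix}\exp\int_0^t\bar q_\epsilon(s) f(\lambda;0,s)\,ds. \tag{20}
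$$
Therefore
$$
\boldsymbol\omega_\epsilon:=\boldsymbol\mu_\epsilon^\#+(\phi_\epsilon-g)\boldsymbol\mu_\epsilon
$$
belongs to $H^\infty_+$. Define $\mathbf m_\epsilon:=[\boldsymbol\mu_\epsilon,\boldsymbol\omega_\epsilon]$ in $\mathbb C_+$ and $\mathbf m_\epsilon:=[\boldsymbol\omega_\epsilon^\#,\boldsymbol\mu_\epsilon^\#]$ in $\mathbb C_-$.

**Lemma 5.2.** *For non-real $\zeta$ with $|\zeta|\ge2$,*
$$
|\mathbf m_\epsilon\mathbf m^{-1}-\mathbb I|\le C\epsilon^{1/3}|\zeta|^{-1/3}\big(|\mathrm{Im}\,\zeta|^{-1/2}+|\mathrm{Im}\,\zeta|^{-1}\big).
$$

*Proof.* Let $\boldsymbol\Delta:=\boldsymbol\mu_\epsilon-\boldsymbol\mu\in H^2_+$. On $\mathbb R$,
$$
\boldsymbol\omega_\epsilon-\boldsymbol\omega=\boldsymbol\Delta^\#+(\phi+E)\boldsymbol\Delta+E\boldsymbol\mu .
$$
The right side is in $L^2$ and the left side is in $(\zeta+i)H^2_+$, so both are in $H^2_+$. Applying $P_-$ and using $g\boldsymbol\Delta\in H^2_+$ gives
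$$
\boldsymbol\Delta^\#=-\mathbb H_\epsilon\boldsymbol\Delta-P_-(E\boldsymbol\mu).
$$
By Lemma 5.1 and (17),
$$
\|\boldsymbol\Delta\|_2\le C\|E\boldsymbol\mu\|_2\le Cd^{1/3}. \tag{21}
$$

Put $\mathbf Y:=\mathbf m_\epsilon\mathbf m^{-1}$. Then $\mathbf Y-\mathbb I=(\mathbf m_\epsilon-\mathbf m)\mathbf m^{-1}$ lies in $H^1_\pm+H^2_\pm$. It is therefore the Cauchy integral of its jump
$$
\mathbf J=\mathbf Y_+-\mathbf Y_-=[\boldsymbol\mu_\epsilon,\boldsymbol\mu_\epsilon^\#]\begin{bmatrix}0&E\\-\bar E&0\end{bmatrix}[\boldsymbol\mu,\boldsymbol\mu^\#]^{-1}.
$$
Since $\det[\boldsymbol\mu,\boldsymbol\mu^\#]=1$, we have $|\mathbf J|\le C|E|\,|\boldsymbol\mu|\,(|\boldsymbol\mu|+|\boldsymbol\Delta|)$.

By (17) and (21), $\int_{-1}^1|\mathbf J|\,d\xi\le Cd^{2/3}$. This part of the Cauchy integral is thus $\mathcal O(d^{2/3}/|\zeta|)$.

For $|\xi|>1$ we have $|\mathbf J|\le C|E|(1+|\boldsymbol\Delta|)$. The Cauchy-Schwarz inequality gives
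$$
\int_{|\xi|>1}\frac{|E|\,d\xi}{|\xi-\zeta|}\le Cd^{5/6}\Big(\int_{\mathbb R}\frac{|\xi|^{-2/3}d\xi}{|\xi-\zeta|^2}\Big)^{1/2}\le \frac{Cd^{5/6}}{|\zeta|^{1/3}|\mathrm{Im}\,\zeta|^{1/2}}
$$
and
$$
\int_{|\xi|>1}\frac{|E||\boldsymbol\Delta|\,d\xi}{|\xi-\zeta|}\le Cd^{7/6}\sup_{|\xi|>1}\frac{|\xi|^{-1/3}}{|\xi-\zeta|}\le Cd^{7/6}\Big(\frac1{|\zeta|}+\frac1{|\zeta|^{1/3}|\mathrm{Im}\,\zeta|}\Big).
$$
The lemma follows, because $d^{2/3}=(c\epsilon)^{1/3}$ and $|\zeta|^{-1}\le|\zeta|^{-1/3}|\mathrm{Im}\,\zeta|^{-1/2}$. ∎

Now fix $y_0\ge3$ so large that $|\mathbf N(z;0,T)\mathbf e_2-\mathbf e_2|\le\frac14$ for $\mathrm{Im}\,z\ge y_0-1$. In that half-plane define
$$
f_\epsilon(z):=f(hz;0,t),\qquad f_*(z):=\frac{N_{12}(z;0,T)}{N_{22}(z;0,T)}.
$$
Thus $f_\epsilon$ is the Weyl function of $\Psi_\epsilon(\cdot,T)$ at $X=0$.

**Lemma 5.3.** $\displaystyle\int_{\mathrm{Im}z=y_0}|f_\epsilon-f_*|\,|dz|\le C\epsilon^{1/3}$.

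*Proof.* Let $\mathrm{Im}\,z\ge y_0-1$ and $\mathrm{Re}\,z\ne0$. We claim that the vector $\mathbf v$ in (20) is proportional to $\mathbf m_\epsilon(\zeta)\,(\varsigma,1)^\top$ for some $\varsigma$ with $|\varsigma|\le Ce^{-\Lambda|\mathrm{Im}\zeta|}$.

If $\mathrm{Re}\,z>0$, then $\mathbf v=\boldsymbol\omega_\epsilon+g\boldsymbol\mu_\epsilon$, so we may take $\varsigma=g$.

If $\mathrm{Re}\,z<0$, then $\zeta\in\mathbb C_-$. Eliminating $\boldsymbol\mu_\epsilon$ by means of the definition of $\boldsymbol\omega_\epsilon^\#$ gives
$$
\mathbf v=f_0(\lambda)e^{-2i\nu t}\boldsymbol\omega_\epsilon^\#+\Big(1-f_0(\lambda)\overline{f_0(-\bar\lambda)}+f_0(\lambda)e^{-2i\nu t}\,\overline{g(\bar\zeta)}\Big)\boldsymbol\mu_\epsilon^\#.
$$
By (11), both values of $f_0$ are $\mathcal O(d)$. Also $|e^{-2i\nu t}|=e^{-2t|\mathrm{Im}\zeta|/d}\le e^{-\Lambda|\mathrm{Im}\zeta|}$. This proves the claim.

The matrix $\mathbf m$ is bounded in this region, with $|m_{22}|\ge\frac34$, and $f_\epsilon$ and $f_*$ are bounded by $1$. Hence
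$$
|f_\epsilon-f_*|\le C\big(|\mathbf m_\epsilon\mathbf m^{-1}-\mathbb I|+e^{-\Lambda|\mathrm{Im}\zeta|}\big).
$$
We have $e^{-\Lambda|\mathrm{Im}\zeta|}\le C\epsilon^{1/3}|\mathrm{Im}\,\zeta|^{-34}$ and $|\mathrm{Im}\,\zeta|=2|\mathrm{Re}\,z|\,\mathrm{Im}\,z$. So Lemma 5.2 gives $|f_\epsilon-f_*|\le C\epsilon^{1/3}|z|^{-7/6}$ on the part of the line where $|\mathrm{Re}\,z|\ge1$.

In the rectangle $|\mathrm{Re}\,z|\le2$, $|\mathrm{Im}\,z-y_0|\le1$, it gives $|f_\epsilon-f_*|\le C\epsilon^{1/3}|\mathrm{Re}\,z|^{-34}$. The function $\log|f_\epsilon-f_*|$ is subharmonic there, and $\log|\mathrm{Re}\,z|$ is locally integrable. Averaging over unit disks yields $|f_\epsilon-f_*|\le C\epsilon^{1/3}$ on the rest of the line. ∎

### 5.3. Extraction of the solution

Fix $X\in[0,X_0]$. Let $\mathbf W_\epsilon(z)$ and $\mathbf W_*(z)$ be the transfer matrices over $[0,X]$ of the $X$-equation with potentials $\Psi_\epsilon(\cdot,T)$ and $\Psi(\cdot,T)$. For $\mathrm{Im}\,z\ge y_0$ define
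$$
\mathbf B_\epsilon:=\mathbf W_\epsilon\begin{bmatrix}1&f_\epsilon\\0&1\end{bmatrix}e^{izX\sigma_3},\qquad
\mathbf B_*:=\mathbf W_*\begin{bmatrix}1&f_*\\0&1\end{bmatrix}e^{izX\sigma_3}.
$$

Both matrices have determinant $1$, and for fixed $\epsilon$ both are bounded and tend to $\mathbb I$ as $z\to i\infty$. For the first columns this follows from Volterra equations of the form (19). The second column of $\mathbf B_*$ equals $\mathbf N(z;X,T)\mathbf e_2/N_{22}(z;0,T)$. The second column of $\mathbf B_\epsilon$ is given by the analogue of (20) in $X$, and is controlled by (10).

As $z\to i\infty$, the normalization of $\mathbf M$ gives $2iz(\mathbf B_*)_{12}\to\Psi(X,T)$. The Riccati equation and (10) give $2iz(\mathbf B_\epsilon)_{12}\to\Psi_\epsilon(X,T)$.

Define
$$
\mathbf Z:=\mathbf B_\epsilon\mathbf B_*^{-1}\quad(\mathrm{Im}\,z>y_0),\qquad\mathbf Z:=\mathbf W_\epsilon\mathbf W_*^{-1}\quad(|\mathrm{Im}\,z|<y_0),
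$$
and extend $\mathbf Z$ to $\mathrm{Im}\,z<-y_0$ by $\mathbf Z(z)=\sigma_1\overline{\mathbf Z(\bar z)}\sigma_1$. Then $\mathbf Z$ is bounded. Its jump across $\mathrm{Im}\,z=y_0$ is
$$
\mathbf W_\epsilon\begin{bmatrix}0&f_\epsilon-f_*\\0&0\end{bmatrix}\mathbf W_*^{-1},
$$
and the jump across $\mathrm{Im}\,z=-y_0$ is symmetric to it. Both jumps are integrable by Lemma 5.3.

Subtract from $\mathbf Z$ the Cauchy integral of its jumps. The difference is entire, and for fixed $\epsilon$ it is $\mathcal O(1+1/\mathrm{dist})$, where $\mathrm{dist}$ is the distance to the two lines. The averaging argument of Lemma 5.3 shows that it is bounded, so it equals $\mathbb I$.

Now $2izZ_{12}\to\Psi_\epsilon-\Psi$ as $z\to i\infty$. On the two lines, $|\mathbf W_\epsilon|\le\exp(y_0X+\int_0^X|\Psi_\epsilon|\,dX')$, and similarly for $\mathbf W_*$. Lemma 5.3 therefore gives
$$
|\Psi_\epsilon(X,T)-\Psi(X,T)|\le C\epsilon^{1/3}\exp\int_0^X|\Psi_\epsilon(X',T)|\,dX'. \tag{22}
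$$

Both functions vanish at $X=0$. As long as $|\Psi_\epsilon-\Psi|\le1$ on $[0,X]$, the right side of (22) is at most $C\epsilon^{1/3}$. By continuity, this bound holds on all of $[0,X_0]$ when $\epsilon$ is small. Oddness extends it to $[-X_0,0]$. Multiplying by $h$ gives (6), which completes the proof of Theorem 2.2. ∎

## 6. Open problems

### 6.1. Other vacuum points

Oddness was used to reduce the $t$-equation to the Dirac system (12). Theorem 2.2 therefore does not cover asymmetric data. Nor does it cover the even datum $|\tanh x|$ simulated in [20], for which dispersion fills in the vacuum. Data with $c=0$ should lead to phases of degree higher than four.

### 6.2. Matching with the modulated wavetrain

The estimate (6) is local in $(X,T)$. We have not determined the behavior of $\Psi$ for large $X$ or $T$, which should connect it with the solution of (2) on one side and with the DSW on the other. The RH problem of §2.2 is in a suitable form for a steepest descent analysis of this question.
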